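\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{remark}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2\par\smallskip}

\title[Self similar blow up for the Soler model]{Self similar blow up dynamics for the Soler model above the cubic power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
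We study the Soler model $i\partial_t\psi=-i\alpha\cdot\nabla\psi+(m-f(\psi^*\beta\psi))\beta\psi$, where $f$ is a power of degree $k$. On the line, the cubic equation $k=1$ is $L^2$ critical and its solutions are global. We prove that finite time blow up occurs for every $k>1$, every mass $m$ and in every dimension, from compactly supported data which are as smooth as the nonlinearity. On the line, this is the whole $L^2$ supercritical range. In that case we show that the singularity is self similar and describe the solution up to the blow up time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

The subject of this paper is the nonlinear Dirac equation with scalar self interaction
\begin{equation}\label{nld}
\left\{\begin{array}{l}
i\partial_t\psi=-i\alpha\cdot\nabla\psi+G(\psi^*\beta\psi)\,\beta\psi,\qquad (t,x)\in[0,T)\times\R^d,\\
\psi(0,x)=\psi_0(x),\qquad \psi_0:\R^d\to\C^N.
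\end{array}\right.
\end{equation}
Here $\alpha_1,\dots,\alpha_d,\beta$ are anticommuting Hermitian matrices whose squares are the identity, $N=2$ when $d=1$, and $G$ is a real function. The standard choice is
\begin{equation}\label{soler}
G(S)=m-f(S),\qquad f(S)=|S|^{k-1}S\quad\mbox{or}\quad f(S)=|S|^k.
\end{equation}
This is the Soler model \cite{So}, a relativistic counterpart of the nonlinear Schr\"odinger equation; see the monograph \cite{BC}. Its nonlinearity has degree $2k+1$ in $\psi$.

The flow preserves the charge $\int|\psi|^2$. It also preserves an energy, which is unbounded in both directions and controls no norm. When $m=0$, the equation has the scaling symmetry $\lambda^{\frac1{2k}}\psi(\lambda t,\lambda x)$. On the line, the corresponding critical spaces are $L^{2k}$ and $\dot H^{\sigma_c}$, where
\begin{equation}\label{defsc}
\sigma_c=\frac12-\frac1{2k}.
\end{equation}
The one dimensional problem is therefore $L^2$ critical for $k=1$ and $L^2$ supercritical for $k>1$.

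If $d=1$, $G\in\mathcal C^r$ with $r\geq1$, and $\psi_0\in\mathcal C^r_c$, integration along the characteristics gives a unique maximal $\mathcal C^r$ solution. Its lifespan $T$ is bounded from below in terms of $\|\psi_0\|_{L^\infty}$, and hence $\|\psi(t)\|_{L^\infty}\to\infty$ as $t\to T$ if $T<\infty$. The question we address is whether $T$ can be finite.

\subsection{The $L^2$ critical case and global existence}

For $d=k=1$, \eqref{nld}--\eqref{soler} is the classical Gross--Neveu model \cite{GN}. Here the flux of charge through the characteristics controls the solution. Arguments of this type go back to Delgado \cite{De} for the Thirring model, see also Candy \cite{Ca}. Global existence for the Gross--Neveu model is due to Huh \cite{H} and to Zhang and Zhao \cite{ZZ}. We record it in the following form, and recall the short proof in the Appendix.

\begin{Thm}[Global existence up to the cubic power, \cite{H}, \cite{ZZ}]\label{thmglobal}
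Let $d=1$, and let $G\in\mathcal C^1$ satisfy $|G(S)|\leq C(1+|S|)$. Then the solution of \eqref{nld} is global for every $\psi_0\in\mathcal C^1_c$.
\end{Thm}

\subsection{On the supercritical problem}

Above the critical power, most of the theory concerns small data, see for instance \cite{EV}, \cite{BH}, or the stability of solitary waves \cite{BC}. The global existence problem on the line is surveyed by Pelinovsky \cite{P}. No virial argument forcing blow up is known. There is no ODE blow up either, since solutions which do not depend on $x$ have constant modulus.

D'Ancona and Okamoto \cite{DO} proved blow up for Dirac equations without gauge invariance, for which the charge is not conserved. For gauge invariant equations on the line, Huh and Pelinovsky \cite{HP} looked for solutions of the form $(T-t)^{-a}\Phi(\frac{x}{T-t})$, and obtained a nonexistence theorem for bounded profiles. The recent preprint \cite{X} concerns blow up for a cubic Dirac equation in dimension three. Cubic equations are outside the range treated here. To our knowledge, the existence of a blow up solution of the Soler model was open for every $k>1$, and no example was known on the line for any scalar self interaction.

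\subsection{Statement of the result}

Our approach shares some features with the work of Merle, Rapha\"el and Szeftel \cite{MRS} on the slightly $L^2$ supercritical Schr\"odinger equation. They regard the self similar problem as a deformation of the critical one, and observe that $\sigma_c$ enters with a definite sign in two monotonicity formulae. One of them is the flux law of the $L^2$ norm, although this norm is below scaling. These formulae trap the solution near a rough profile, and a norm above scaling then controls the nonlinear remainder. Similar ingredients appear below for \eqref{nld}.

We allow the following class of nonlinearities:
\begin{equation}\label{hyp}
G=cf+g,\qquad k>1,\qquad c\in\R\setminus\{0\},
\end{equation}
where $f$ is as in \eqref{soler} and $g$ is a real polynomial of degree at most $\ell$, for some integer $0\leq\ell<k$. It contains \eqref{soler} for every $m$, and every real polynomial of degree at least two. We put $r=\infty$ if $f$ is a polynomial, and otherwise we let $r\geq 1$ be the largest integer less than $k$. Thus $G\in\mathcal C^r$. Finally, let
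\begin{equation}\label{omegastar}
\omega_*=\left(\frac{k+1}{k(k-1)}-\frac1{4k^2}\right)^{\frac12}.
\end{equation}

\begin{Thm}[Self similar blow up on the line]\label{thmmain}
Let $d=1$ and assume \eqref{hyp}. The following holds for every large integer $n$.

\noindent{\rm (i) Self similar solution.} There are $\omega_n\in\R$ with
\begin{equation}\label{law}
|\omega_n|-\omega_*\sim e^{-\frac{4\pi\sigma_c}{\omega_*}n}
\end{equation}
and a nowhere vanishing $\mathcal C^r$ function $\Psi_n$ on $\{t\leq0\}\setminus\{(0,0)\}$, which solves the equation with $G=cf$ and satisfies
$$\Psi_n(\lambda t,\lambda x)=\lambda^{-\frac1{2k}+i\omega_n}\Psi_n(t,x)\qquad\mbox{for all }\lambda>0.$$

\noindent{\rm (ii) Blow up for the full equation.} There are $\gamma>0$ and data $\psi_0\in\mathcal C_c^r(\R)$, of arbitrarily small charge, for which the solution of \eqref{nld} has a finite lifespan $T$. This solution extends continuously to $([0,T]\times\R)\setminus\{(T,0)\}$, and near $(T,0)$,
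\begin{equation}\label{asympt}
|\psi(t,x)-\Psi_n(t-T,x)|\leq C\,(T-t+|x|)^{-\frac1{2k}+\gamma}.
\end{equation}
In particular,
\begin{equation}\label{speed}
\|\psi(t)\|_{L^\infty}\sim(T-t)^{-\frac1{2k}}\qquad\mbox{as }t\to T.
\end{equation}

\noindent{\rm (iii) The solution at the blow up time.} As $t\to T$, $\psi(t)$ converges in $L^q$, for all $1\leq q<2k$, to a function $\psi^*$ which satisfies
\begin{equation}\label{limit}
\lim_{R\to0}\frac1{R^{2\sigma_c}}\int_{|x|\leq R}|\psi^*|^2\in(0,\infty),\qquad \psi^*\notin L^{2k},\qquad\psi^*\notin H^{\sigma_c}.
\end{equation}
\end{Thm}

Finite speed of propagation gives two consequences.

\begin{Thm}[Blow up in every dimension]\label{thmdim}
Let $d\geq1$ and assume \eqref{hyp}. There are $\psi_0\in\mathcal C^r_c(\R^d)$ and $T<\infty$ such that \eqref{nld} has no solution in $\mathcal C([0,T),L^2_{loc})$ which is bounded on $[0,T)\times\R^d$. If $r>d/2$, and in particular if $G$ is a polynomial, the maximal $H^s$ solution, $s=\lfloor d/2\rfloor+1$, blows up in $L^\infty$ in finite time.
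\end{Thm}

\begin{Cor}[Blow up with small critical norm]\label{corsmall}
Let $d=1$ and assume \eqref{hyp}. For every $\delta>0$, there is $\psi_0\in\mathcal C^r_c(\R)$ with $\|\psi_0\|_{L^2}+\|\psi_0\|_{L^{2k}}\leq\delta$ whose solution blows up in finite time.
\end{Cor}

\noindent{\it Comments on the results}

\smallskip
{\it 1. Sharpness.} By Theorem \ref{thmglobal}, the condition $k>1$ cannot be relaxed on the line. For polynomial $G$ and $d=1$ we get a complete answer: all $\mathcal C_c^\infty$ data give global solutions if and only if $\deg G\leq1$. Neither the mass nor the sign of the coupling matters. For $d\geq2$, the powers $\frac1d<k\leq1$ are also $L^2$ supercritical, and our method does not reach them.

\smallskip
{\it 2. The nonlinear eigenvalue.} The profiles carry the logarithmic phase $(T-t)^{i\omega_n}$, which is familiar for the Schr\"odinger equation \cite{SS}. It is essential here, see Remark \ref{rkphase}, and it places our solutions outside the ansatz of \cite{HP}. By \eqref{omegastar}, $\sigma_c\omega_*^2\to1$ as $k\to1$, so these eigenvalues go to infinity at the critical power.

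\smallskip
{\it 3. Comparison with the Schr\"odinger case.} Our rough profile is not a solitary wave, and $\sigma_c$ has to be positive but need not be small. On the other hand, we do not obtain an open set of blow up data as in \cite{MRS}. We prove stability with finite codimension for the characteristic initial value problem, see Proposition \ref{proptrap}.

\subsection{Strategy of the proof}

On the line, $\psi$ consists of a wave $u$ moving to the right and a wave $v$ moving to the left. Let $\xi,\eta$ be null coordinates centered at the blow up point, and let $a=\frac1{2k}$.

\step1{A rough profile.}
Neglect the action of $v$ on $u$, and let $u$ be a multiple of $\xi^{-a+i\omega}$. On each of its characteristics, $v$ then solves an ODE which becomes, after rescaling, a damped oscillator with a saddle and a focus. If $v$ is at the saddle for $\eta=0$, it grows like $\xi^{-a}$. For small $\eta>0$, it leaves the saddle when $\xi^\nu\sim\eta$, where $\nu$ is the unstable exponent, and stops growing. When $\nu=1$, which is the condition $\omega=\omega_*$, the outgoing wave is a multiple of $\eta^{-a+i\omega}$. It can therefore drive $u$ in the same way.

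\step2{Trapping and selection of the eigenvalue.}
We restore the coupling with a small parameter $\e$. Two monotonicity formulae control the resulting profile: the strength of the interaction decays at a rate proportional to $\sigma_c$, and the $L^2$ flux decreases at a rate proportional to $\sigma_c$. The flux thus vanishes at a unique point. If the two waves are in phase at this point, a reflection gives an exact self similar solution. This happens along a sequence $\e_n\to0$.

\step3{The mass term.}
We compare the solution on consecutive dyadic scales. In a norm with two derivatives near the light cone, well above scaling, the linearized evolution decays up to a compact operator. This absorbs the lower order terms $g$.

\medskip
We use several ideas from earlier work. Smooth profiles are selected near resonances of a singular point of the profile equation in \cite{MRRS}. Countable families of profiles are obtained from oscillations in \cite{Bi}, \cite{CRS}. Iteration over scales is used for blow up in \cite{BK}, and the reduction to finitely many unstable modes by compactness is used in \cite{Do}, \cite{MRRS}.

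Section \ref{secprofile} carries out the first two steps. Section \ref{secdyn} studies the passage from one scale to the next, and Section \ref{secproof} proves the theorems. The Appendix recalls three standard facts.

\medskip
\noindent{\bf Notations.} We write $A\sim B$ when $A/B$ lies between two positive constants. In \eqref{law} and in Section \ref{secprofile}, constants depend only on $f$. From Section \ref{secdyn} on, they may also depend on $n$ and $G$. We set
$$a=\frac1{2k},\qquad\mbox{so that}\qquad \sigma_c=\frac12-a=(k-1)a,$$
and $D=y\frac{d}{dy}$. We identify $\C$ with $\R^2$; all Banach spaces and derivatives are real unless otherwise stated. The only properties of $f$ at the origin that we need are $f\in\mathcal C^1$ and $|f(S)|=|S|^k$.

\section{Construction of the self similar profiles}\label{secprofile}

\subsection{Null coordinates and the profile equation}

Let $e_+$ be a unit vector with $\alpha_1e_+=e_+$, and let $e_-=\beta e_+$. Then $\alpha_1e_-=-e_-$, so $e_-$ is orthogonal to $e_+$. Put
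\begin{equation}\label{reduction}
\psi=\frac{ue_++ve_-}{\sqrt2},\qquad \xi=\frac{x_1-t}2,\qquad\eta=-\frac{x_1+t}2.
\end{equation}
In any dimension, if $\bu=(u,v)$ depends only on $(t,x_1)$, then \eqref{nld} is equivalent to
\begin{equation}\label{null}
\partial_\eta u=iG(S)v,\qquad\partial_\xi v=iG(S)u,\qquad S=\re(\bar uv).
\end{equation}
Multiplying $\bu$ by $|c|^a$ replaces $c$ by its sign, and conjugating $\bu$ replaces $G$ by $-G$. Both operations preserve the class \eqref{hyp}, so we assume from now on that $c=1$. We place the blow up point at the origin and work in
$$\Pi=\{\xi+\eta\geq0\}\setminus\{(0,0)\},\qquad\mbox{where}\qquad\rho:=\max(\xi,\eta)=\frac{|t|+|x_1|}2.$$

The pair $\xi^{-a+i\omega}(U,V)(y)$, with $\xi>0$ and $y=\eta/\xi$, solves \eqref{null} with $G=f$ if and only if
\begin{equation}\label{profile}
U'=if(X)V,\qquad DV=(-a+i\omega)V-if(X)U,\qquad X=\re(\bar UV).
\end{equation}
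The point $y=1$ is the axis $x_1=0$, the singular point $y=0$ is the light cone, and $y=-1$ is the blow up time. For small $\e\geq0$, define
\begin{equation}\label{param}
L=\frac{(1+2a)(1+\e)}{k-1},\qquad\omega=\sqrt{L-a^2},\qquad
B=\begin{pmatrix}-a&-\omega\\ \omega-kL/\omega&-a\end{pmatrix}.
\end{equation}
Then $\omega-\omega_*\sim\e$. The eigenvalues of $B$ are $\nu$ and $-\nu-2a$, where $\nu$ is the positive root of
$$\nu(\nu+2a)=(k-1)L=(1+2a)(1+\e).$$
Hence $\nu=1$ for $\e=0$. We always take $\e$ so small that $1\leq\nu\leq\frac32$.

\begin{Prop}[Self similar profiles]\label{propprofile}
For every large $n$, there is $\e_n\sim e^{-4\pi\sigma_cn/\omega_*}$ with the following property. For $\e=\e_n$ in \eqref{param}, the system \eqref{profile} has a nowhere vanishing solution $(U,V)\in\mathcal C^r([-1,1])$, real analytic near $0$, such that
\begin{equation}\label{bc}
U(1)=V(1),\qquad U(0)>0,\qquad X(0)>0,\qquad X(0)^{k-1}U(0)^2=\frac L\omega,
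\end{equation}
\begin{equation}\label{smallprofile}
\int_0^1\left(|U|^{2k}+|V|^{2k}\right)dy\leq C\e_n^{\frac12}|\log\e_n|.
\end{equation}
\end{Prop}

\begin{remark}\label{rkphase}
A solution of \eqref{profile} which is $\mathcal C^1$ at $0$ satisfies $(a-i\omega)V=-if(X)U$ there, and hence $(a^2+\omega^2)X=\omega f(X)|U|^2$. So $X(0)\neq0$ is possible only if $\omega\neq0$.
\end{remark}

We first study the system with a coupling parameter, which a rescaling will remove at the end:
\begin{equation}\label{profileeps}
U'=i\e f(X)V,\qquad DV=(-a+i\omega)V-if(X)U.
\end{equation}
The quantities $Z=X+iY=\bar UV$, $p=|U|^2$ and $q=|V|^2$ satisfy
\begin{equation}\label{Zp}
DZ=(-a+i\omega)Z-if(X)(p+\e yq),\qquad Dp=-2\e yf(X)Y,\qquad q=\frac{|Z|^2}p.
\end{equation}
Conversely, let $(Z,p)$ solve \eqref{Zp} on an interval containing $0$, with $p>0$. Define $U$ by the linear equation $U'=i\e f(X)ZU/p$ with $U(0)=\sqrt{p(0)}$, and put $V=ZU/p$. Then $|U|^2=p$ and $\bar UV=Z$, and $(U,V)$ solves \eqref{profileeps}.

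\subsection{Crossing the light cone and the rough profile}

The dependence of $\omega$ on $\e$ in \eqref{param} is chosen so that the analytic solution at $y=0$ has a limit at the resonance $\nu=1$.

\begin{Lemma}[Analytic solution near the light cone]\label{lemlocal}
There are $\e_0,\bar y>0$ such that, for $0\leq\e\leq\e_0$, \eqref{Zp} has a real analytic solution on $[-\bar y,\bar y]$ of the form $(X,Y,p)=W_0+yW_1+O(y^2)$, where
$$W_0=\left(1,-\frac a\omega,\frac L\omega\right),\qquad W_1=\left(-1,\frac{1+a}\omega,\frac{2a\e}\omega\right).$$
It depends continuously on $\e\in[0,\e_0]$ in the uniform norm.
\end{Lemma}

\begin{proof}
For $W=(X,Y,p)$ close to $W_0$, the system reads $DW=\Phi(y,W)$ with
$$\Phi=\left(-aX-\omega Y,\ \ \omega X-aY-X^k\Big(p+\e y\frac{X^2+Y^2}p\Big),\ \ -2\e yX^kY\right).$$
This function is analytic in $(y,W,\e)$, and $\Phi(0,W_0)=0$. Let $\tilde B=\partial_W\Phi(0,W_0)$. Its last row vanishes and its upper left block is $B$. It therefore has the three distinct eigenvalues $0,\nu,-\nu-2a$, and
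\begin{equation}\label{sB}
\|s^{1-\tilde B}\|\leq Cs^{-\frac12}\qquad\mbox{for }0<s\leq1,
\end{equation}
uniformly in small $\e$.

We have $W_1=\tilde BW_1+\partial_y\Phi(0,W_0)$. Indeed, the first and third components are immediate. Since $q=1/\omega$ at $W_0$, the second one, multiplied by $\omega$, is
$$(1+a)^2=-\omega^2+kL-(1+2a)\e,$$
which holds by \eqref{param}. Consequently, the substitution $W=W_0+yW_1+y^2w$ gives
$$Dw+(2-\tilde B)w=b_0+y\,b(y,w).$$
Here $b_0\in\R^3$, and for every $M$ the function $b$ is analytic for $|w|\leq M$ and $|y|$ small enough. Both depend analytically on $\e$. We solve this equation in the form
$$w(y)=\int_0^1s^{1-\tilde B}\big(b_0+sy\,b(sy,w(sy))\big)\,ds.$$
By \eqref{sB}, for $M$ large and then $\bar y$ small, the right hand side is a contraction on the ball of radius $M$ in the space of bounded holomorphic functions on $\{|y|<2\bar y\}$, uniformly in $\e$. The fixed point is real on the real axis and continuous in $\e$.
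\end{proof}

We continue this solution to $y>\bar y$ as long as it exists with $p>0$. The equation for $Z$ gives $|DZ|\leq C|Z|$ locally, so $Z$ never vanishes. We denote by $\log Z$ the continuous determination which is the principal one at $y=0$. The solution for $\e=0$ is our rough profile.

\begin{Lemma}[The rough profile]\label{lemrough}
For $\e=0$, the solution exists for all $y>0$. Moreover $p$ is constant, and $Z(y)\to0$ as $y\to\infty$.
\end{Lemma}

\begin{proof}
We have $p=L/\omega$ and $\omega Y=-(D+a)X$. Eliminating $Y$ gives
$$D^2X+2aDX+LP'(X)=0,\qquad P(X)=\int_0^X(s-f(s))\,ds.$$
This equation is autonomous in $\log y$. The energy $H=\frac12(DX)^2+LP(X)$ satisfies $DH=-2a(DX)^2$. Since $X=1-y+O(y^2)$, we get $H<LP(1)$ for all $y>0$, and $|X|<1$ for small $y>0$. For both choices of $f$ we have $P(-1)\geq P(1)$, so $|X|<1$ for all $y>0$. The orbit is thus bounded and global. By LaSalle's principle, its limit points are equilibria with $|X|\leq1$ and $P(X)<P(1)$. The only such equilibrium is $X=0$.
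\end{proof}

\subsection{Two monotonicity formulae}

Define the $L^2$ flux and the strength of the interaction by
$$j=p-\e yq,\qquad h=|Z|^{k-1}p.$$

\begin{Lemma}[Monotonicity]\label{lemmono}
Every solution of \eqref{profileeps} satisfies
\begin{equation}\label{flux}
j'=-2\sigma_c\,\e q.
\end{equation}
At points where $y>0$, $j\geq0$ and $Z\neq0$, we also have
\begin{equation}\label{logs}
|D\log Z+a-i\omega|\leq2h,\qquad|D\log p|\leq2h,
\end{equation}
\begin{equation}\label{monoh}
D\log h\leq-\sigma_c+2kh.
\end{equation}
\end{Lemma}

\begin{proof}
From \eqref{profileeps}, $p'=-2\e f(X)Y$ and $Dq=-2aq-2f(X)Y$. Hence $j'=-(1-2a)\e q$, which is \eqref{flux}. If $j\geq0$, then $\e yq\leq p$, so
$$\frac{|f(X)|(p+\e yq)}{|Z|}\leq2h,\qquad\frac{2\e y|f(X)Y|}p\leq2|Z|^{k-1}\e yq\leq2h.$$
With \eqref{Zp}, this proves \eqref{logs}. Finally,
$$D\log h=(k-1)\re D\log Z+D\log p\leq-(k-1)a+2kh.\qedhere$$
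\end{proof}

\begin{Prop}[Trapping up to the zero of the flux]\label{propzero}
For all small $\e>0$, the solution of Lemma \ref{lemlocal} exists up to a first positive zero $y_*=y_*(\e)$ of $j$, and
\begin{equation}\label{sizes}
\e y_*^{2\sigma_c}\sim1,\qquad p\sim1\quad\mbox{and}\quad|Z|\sim(1+y)^{-a}\quad\mbox{on }[0,y_*].
\end{equation}
The angle $\vartheta(\e)=\operatorname{Im}\log Z(y_*)$ is continuous in $\e$, and
\begin{equation}\label{angle}
\vartheta(\e)=\frac{\omega_*}{2\sigma_c}|\log\e|+O(1).
\end{equation}
\end{Prop}

\begin{proof}
\step1{Entering the trapped region.}
By Lemma \ref{lemrough}, we can fix $y_1\geq1$ such that $h(y_1)<\frac{\sigma_c}{4k}$ when $\e=0$. By continuous dependence, for small $\e$ the solution exists on $[0,y_1]$ and satisfies the same inequality. Moreover $j>0$ on this interval, and $\log p$ and $\log Z$ are bounded there uniformly in $\e$.

\step2{Propagation of the bounds.}
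Let $[y_1,y_*)$ be the maximal interval on which the solution exists with $j>0$. By \eqref{monoh}, $D\log h\leq-\sigma_c/2$ as long as $h\leq\frac{\sigma_c}{4k}$. Hence, on the whole interval,
$$h(y)\leq\frac{\sigma_c}{4k}\Big(\frac y{y_1}\Big)^{-\frac{\sigma_c}2},\qquad\int_{y_1}^{y_*}2h\,\frac{dy}y\leq1.$$
Integrating \eqref{logs}, we find on $[y_1,y_*)$, uniformly in $\e$,
\begin{equation}\label{free}
\log p=O(1),\qquad\log Z=(-a+i\omega)\log y+O(1).
\end{equation}
It follows that $\e yq/p=\e y|Z|^2/p^2\sim\e y^{2\sigma_c}$. This ratio is less than $1$ when $j>0$, and $\sigma_c>0$, so $y_*$ is finite. By \eqref{free}, $(Z,p)$ stays in a compact subset of $\{Z\neq0,\ p>0\}$, and the solution continues beyond $y_*$. Therefore $j(y_*)=0$, and \eqref{sizes} follows.

\step3{The angle.}
By \eqref{flux}, $j'(y_*)<0$. Hence $y_*$ and $\vartheta$ are continuous in $\e$. By \eqref{free} and \eqref{sizes},
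$$\vartheta=\omega\log y_*+O(1)=\frac{\omega}{2\sigma_c}|\log\e|+O(1).$$
Since $\omega=\omega_*+O(\e)$, this is \eqref{angle}.
\end{proof}

\subsection{Selection of the eigenvalue}

\begin{proof}[Proof of Proposition \ref{propprofile}]
\step1{Inside the light cone.}
By \eqref{angle} and the intermediate value theorem, for every large $n$ there is $\e=\e_n$ such that $\vartheta(\e_n)=2\pi n$. It satisfies $\e_n\sim e^{-4\pi\sigma_cn/\omega_*}$. Let $(U,V)$ be the corresponding solution of \eqref{profileeps}. Put $\kappa=\e y_*$ and
$$\tilde U(y)=\kappa^{\frac a2-\frac14}U(y_*y),\qquad\tilde V(y)=\kappa^{\frac a2+\frac14}V(y_*y).$$
Then $\tilde X=\kappa^aX$ and $f(\tilde X)=\kappa^{\frac12}f(X)$, so $(\tilde U,\tilde V)$ solves \eqref{profile} on a neighborhood of $[0,1]$. At $y=1$,
$$|\tilde U|^2-|\tilde V|^2=\kappa^{a-\frac12}j(y_*)=0,\qquad\overline{\tilde U}\tilde V=\kappa^aZ(y_*)>0.$$
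Thus $\tilde U(1)=\tilde V(1)$. The other conditions in \eqref{bc} follow from the value of $W_0$, since $X^{k-1}|U|^2$ is unchanged by the rescaling.

By \eqref{sizes}, $\kappa\sim\e^{-\frac1{k-1}}$. Therefore $|\tilde U|^{2k}\sim\kappa^{\frac{1-k}2}\sim\e^{\frac12}$ on $[0,1]$, and
$$\int_0^1|\tilde V|^{2k}dy\sim\kappa^{\frac{k+1}2}\int_0^1\frac{dy}{1+y_*y}=\e\kappa^{\frac{k-1}2}\log(1+y_*)\sim\e^{\frac12}|\log\e|.$$
This proves \eqref{smallprofile}. We now drop the tildes.

\step2{Outside the light cone.}
The solution is already defined for small $y<0$. For such $y$, the flux $j=|U|^2+|y||V|^2$ controls both components, and \eqref{flux} with coupling $1$ gives $|j'|\leq2\sigma_cj/|y|$. So the solution extends to $[-1,0]$.

Away from $0$, \eqref{profile} is a regular ODE with a $\mathcal C^r$ right hand side, and it has the zero solution. Hence $(U,V)$ is $\mathcal C^r$ and never vanishes.
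\end{proof}

We define $\bu_*=(u_*,v_*)$ on $\Pi$ by
\begin{equation}\label{ustar}
\bu_*(\xi,\eta)=\begin{cases}\xi^{-a+i\omega}\,(U,V)(\eta/\xi)&\mbox{for }|\eta|\leq\xi,\\
\eta^{-a+i\omega}\,(V,U)(\xi/\eta)&\mbox{for }|\xi|\leq\eta.\end{cases}
\end{equation}
The two formulae agree on the diagonal by \eqref{bc}. The system \eqref{null} is invariant under the exchange $(u,v,\xi,\eta)\mapsto(v,u,\eta,\xi)$, so both formulae give solutions for $G=f$, homogeneous of degree $-a+i\omega$. The continuous function $y\mapsto\bu_*(1,y)$ thus solves \eqref{profile} on both sides of the regular point $y=1$, and hence is $\mathcal C^r$ across it.

We conclude that $\bu_*$ is a $\mathcal C^r$ solution on $\Pi$ which never vanishes. By homogeneity, $|\bu_*|\sim\rho^{-a}$, with constants depending on $n$. Through \eqref{reduction}, this proves part (i) of Theorem \ref{thmmain}.

\section{Control of the flow from one scale to the next}\label{secdyn}

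We fix one of the profiles of Proposition \ref{propprofile}. If $\bu$ solves \eqref{null} with $G=f+g$, then $\lambda^{a-i\omega}\bu(\lambda\xi,\lambda\eta)$ solves it with $G=f+g_\lambda$, where
\begin{equation}\label{glambda}
g_\lambda(S)=\lambda g(\lambda^{-2a}S),\qquad |g_\lambda|\leq C\lambda^{1-\frac\ell k}\quad\mbox{for }0<\lambda\leq1.
\end{equation}
Here $|\cdot|$ is a norm on the space $\cP$ of real polynomials of degree at most $\ell$. So $g$ is a small perturbation at small scales.

The function $S_*=\re(\bar u_*v_*)$ changes sign, and $f$ may be only $\mathcal C^1$ at $0$. For this reason we prescribe data on characteristics, and we differentiate only near the light cone, where $S_*>0$.

\subsection{The renormalization map}

Let $I=[-1,1]$. Fix $J=[-y_0,y_0]\subset(-1,1)$, with $y_0>0$, on which $(U,V)$ is smooth and $X>0$. Let $\cX$ be the Banach space of continuous functions $w=(u_0,v_0):I\to\C^2$ whose restriction to $J$ is $\mathcal C^2$, with the norm
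\begin{equation}\label{norm}
\|w\|=\sup_I|w|+\sup_J|w'|+\frac12\sup_J|w''|.
\end{equation}
Smooth functions are dense in $\cX$. Indeed, every element is the sum of a $\mathcal C^2(I)$ function and a continuous function vanishing on $J$, and the latter is a uniform limit of smooth functions vanishing on $J$.

On the compact set $\Delta=\Pi\cap\{\frac12\leq\rho\leq1\}$, consider \eqref{null} with $G=f+\tilde g$, $\tilde g\in\cP$, and with the characteristic data
$$u(\xi,1)=u_0(\xi),\qquad v(1,\eta)=v_0(\eta).$$
In integral form, this problem is
\begin{equation}\label{goursat}
\bu=(u_0(\xi),v_0(\eta))+\cK\big[G(S)(v,u)\big],
\end{equation}
where
$$\cK(F_1,F_2)=-i\left(\int_\eta^1F_1(\xi,\eta')\,d\eta',\ \int_\xi^1F_2(\xi',\eta)\,d\xi'\right).$$
The segments of integration lie in $\Delta$. The self similar solution $\bu_*$ corresponds to $\tilde g=0$ and $w=w_*:=(V,V)$.

Let $R_1=[\frac12,1]\times\frac12J$ and $R_2=\frac12J\times[\frac12,1]$. On these two rectangles, $\bu_*$ is smooth and $S_*>0$. Let $\cY$ be the Banach space of continuous functions $\bu:\Delta\to\C^2$ such that $\partial_\eta\bu$, $\partial_\eta^2\bu$ exist and are continuous on $R_1$, and $\partial_\xi\bu$, $\partial_\xi^2\bu$ exist and are continuous on $R_2$.

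\begin{Lemma}[The flow on one scale]\label{lemflow}
For $(w,\tilde g)$ near $(w_*,0)$ in $\cX\times\cP$, the problem \eqref{goursat} has a solution $\bu\in\cY$. It is a $\mathcal C^1$ function of $(w,\tilde g)$, equal to $\bu_*$ at $(w_*,0)$.
\end{Lemma}

\begin{proof}
The linear map $w\mapsto(u_0(\xi),v_0(\eta))$ is bounded from $\cX$ to $\cY$, and $\cK$ is bounded on $\cY$. Since $f$ is $\mathcal C^1$ on $\R$ and smooth on $(0,\infty)$, the map
$$(\bu,\tilde g)\mapsto(f+\tilde g)(S)(v,u)$$
is $\mathcal C^1$ from a neighborhood of $(\bu_*,0)$ in $\cY\times\cP$ to $\cY$. Its derivative in $\bu$ at $(\bu_*,0)$ is the multiplication by a real matrix $M(\xi,\eta)$, which is continuous on $\Delta$ and smooth on $R_1\cup R_2$. By the implicit function theorem, it suffices to invert $1-\cK M$ on $\cY$.

For $K\geq1$, put $[\bu]_0=\sup_\Delta e^{K(\xi+\eta)}|\bu|$ and
$$[\bu]_l=\sup_{R_1}e^{K(\xi+\eta)}|\partial_\eta^l\bu|+\sup_{R_2}e^{K(\xi+\eta)}|\partial_\xi^l\bu|,\qquad l=1,2.$$
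Each integral in $\cK$ gains a factor $1/K$ in these weighted norms. A derivative either passes under the integral, whose segment then lies in the same rectangle, or removes the integral. Hence
$$[\cK M\bu]_l\leq\frac CK[\bu]_l+C\sum_{l'<l}[\bu]_{l'},\qquad l=0,1,2,$$
with $C$ independent of $K$. For the equivalent norm $\sum_lK^{-l}[\bu]_l$, the operator $\cK M$ therefore has norm $O(1/K)$. We take $K$ large.
\end{proof}

The renormalization map takes the trace of this solution on $\{\rho=\frac12\}$ and rescales it:
\begin{equation}\label{defR}
\cR(w,\tilde g)(y)=2^{-a+i\omega}\left(u\Big(\frac y2,\frac12\Big),\ v\Big(\frac12,\frac y2\Big)\right),\qquad y\in I.
\end{equation}
By Lemma \ref{lemflow}, $\cR$ is $\mathcal C^1$ near $(w_*,0)$ with values in $\cX$. By \eqref{ustar}, $\cR(w_*,0)=w_*$.

\subsection{Damping above scaling}

Let $A=\partial_w\cR(w_*,0)$. At each step, the saddle on the light cone amplifies perturbations by $2^\nu$, while two derivatives gain $2^{-2}$. Since $\nu<2$, only finitely many modes can grow.

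\begin{Prop}[Spectrum of the linearized map]\label{propspec}
In the region $\{|z|>2^{\nu-2}\}$, the spectrum of the complexification of $A$ consists of isolated eigenvalues of finite algebraic multiplicity.
\end{Prop}

\begin{proof}
\step1{The interaction of the two waves is compact.}
Let $(\dot u,\dot v)\in\cY$ solve the linearization of \eqref{goursat} with data $\dot w=(\dot u_0,\dot v_0)$, where $\|\dot w\|\leq1$. It is bounded in $\cY$. The second equation has the form
$$\partial_\xi\dot v=M_1\dot v+M_2\dot u,\qquad M_1z=if'(S_*)\re(\bar u_*z)\,u_*.$$
For $|\eta|\leq\frac12$, let $\Gamma(\xi,\eta)$ be the propagator of $\partial_\xi z=M_1z$ from $\xi$ to $\frac12$. Then
\begin{equation}\label{duhamel}
\dot v\Big(\frac12,\eta\Big)=\Gamma(1,\eta)\,\dot v_0(\eta)-\int_{\frac12}^1(\Gamma M_2\dot u)(\xi,\eta)\,d\xi.
\end{equation}
The matrices $\Gamma$ and $M_2$ are continuous, and they are smooth on $R_1$.

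The first equation expresses $\partial_\eta\dot u$ as a linear combination of $\dot u$ and $\dot v$, with coefficients of the same regularity. Hence $\partial_\eta\dot u$ is bounded on $\Delta$, and $\partial_\eta^l\dot u$ is bounded on $R_1$ for $l\leq3$. The integrals in \eqref{duhamel} thus form a family which is bounded and equicontinuous on $\frac12I$, and bounded in $\mathcal C^3(\frac12J)$.

The same argument applies to $\dot u(\cdot,\frac12)$, with the same matrices because $\bu_*$ is symmetric. By the Arzel\`a--Ascoli theorem, $A-A_0$ is compact on $\cX$, where
$$(A_0\dot w)(y)=\Big(E(y)\,\dot u_0\big(\tfrac y2\big),\ E(y)\,\dot v_0\big(\tfrac y2\big)\Big),\qquad E(y)=2^{-a+i\omega}\,\Gamma\big(1,\tfrac y2\big).$$
The real $2\times2$ matrix $E$ is continuous on $I$ and smooth on $J$.

\step2{Computation on the light cone.}
For $\eta=0$ we have $u_*=\xi^{-a+i\omega}U(0)$ and $S_*=\xi^{-2a}X(0)$. Write $z=\xi^{-a+i\omega}\zeta$. By \eqref{bc}, the equation $\partial_\xi z=M_1z$ becomes
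$$\xi\partial_\xi\zeta=(a-i\omega)\zeta+i\frac{kL}\omega\re\zeta=-B\zeta.$$
Hence $E(0)=2^B$, whose eigenvalues are $2^\nu$ and $2^{-\nu-2a}$.

\step3{Decay of the transport part.}
Choose a norm on $\R^2$ for which $E(0)$ has operator norm $2^\nu$, and use it in \eqref{norm}. On matrix valued functions, the norm \eqref{norm} is submultiplicative. Since $E$ is smooth near $0$, we have $\|E(2^{-l}\cdot)-E(0)\|\leq C2^{-l}$. Therefore
$$\big\|E(\cdot)E(2^{-1}\cdot)\cdots E(2^{1-j}\cdot)\big\|\leq\prod_{l<j}\big(2^\nu+C2^{-l}\big)\leq C2^{j\nu}.$$
Let $\cX_0=\{w\in\cX:\ w(0)=w'(0)=0\}$. This closed subspace has finite codimension and is invariant under $A_0$. For $w\in\cX_0$, Taylor's formula gives $\|w(2^{-j}\cdot)\|\leq C2^{-2j}\|w\|$. Combining the two bounds,
$$\|A_0^jw\|\leq C2^{j(\nu-2)}\|w\|\qquad\mbox{for }w\in\cX_0.$$
If $\pi_0$ is a bounded projection onto $\cX_0$, then $A_0\pi_0$ has spectral radius at most $2^{\nu-2}$, and $A-A_0\pi_0$ is compact. The analytic Fredholm theorem gives the conclusion.
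\end{proof}

\section{Existence of the self similar regime}\label{secproof}

\subsection{Trapping at all scales}

By Proposition \ref{propspec}, we can fix
$$0<\gamma<\min\Big(2-\nu,\ 1-\frac\ell k\Big)$$
such that $A$ has no spectrum on the circle $|z|=2^{-\gamma}$. Let $\pi_s,\pi_u$ be the spectral projections for the inside and the outside of this circle. They are real operators, and their ranges satisfy $\cX=\cX_s\oplus\cX_u$ with $\dim\cX_u<\infty$. Since smooth functions are dense, $\cX_s$ also has a finite dimensional complement $\cZ\subset\mathcal C^\infty(I)$.

\begin{Prop}[Stability with finite codimension]\label{proptrap}
There are $\delta,C>0$ with the following property. Let $0<\lambda_0\leq\delta$, and let $e\in\cX$ with $\|e\|\leq\delta$. Then there are $z\in\cZ$ and a continuous solution $\bu$ of \eqref{null} on $\Pi\cap\{\rho\leq\lambda_0\}$, with $G=f+g$, such that
\begin{equation}\label{data}
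\lambda_0^{a-i\omega}\big(u(\lambda_0\,\cdot,\lambda_0),\ v(\lambda_0,\lambda_0\,\cdot)\big)=w_*+e+z,
\end{equation}
\begin{equation}\label{close}
|\bu-\bu_*|\leq C\big(\|e\|+\lambda_0^\gamma\big)\,\rho^{-a}\Big(\frac\rho{\lambda_0}\Big)^\gamma.
\end{equation}
\end{Prop}

\begin{proof}
\step1{The linear recurrence.}
We use the Lyapunov--Perron method. Let $\mathcal S$ be the space of sequences $(e_j)_{j\geq0}$ in $\cX$ for which the norm $\sup_j2^{j\gamma}\|e_j\|$ is finite. Given $(F_j)\in\mathcal S$, put
$$\tilde e_j=\sum_{l<j}A^{j-1-l}\pi_sF_l-\sum_{l\geq j}A^{j-1-l}\pi_uF_l,$$
where negative powers of $A$ are taken on $\cX_u$. By the choice of $\gamma$, this defines a bounded operator on $\mathcal S$. Let $x_s\in\cX_s$ be the component of $e-\tilde e_0$ in the decomposition $\cX=\cX_s\oplus\cZ$, and let $e_j=\tilde e_j+A^jx_s$. Then
\begin{equation}\label{linrec}
e_{j+1}=Ae_j+F_j,\qquad e_0-e\in\cZ,\qquad\|(e_j)\|_{\mathcal S}\leq C\big(\|e\|+\|(F_j)\|_{\mathcal S}\big),
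\end{equation}
and $(e_j)$ depends linearly on the pair $(e,(F_j))$.

\step2{The nonlinear recurrence.}
Let $\lambda_j=2^{-j}\lambda_0$. By \eqref{glambda}, $|g_{\lambda_j}|\leq C\lambda_0^\gamma2^{-j\gamma}$. Define
$$F(\phi,\tilde g)=\cR(w_*+\phi,\tilde g)-w_*-A\phi.$$
This map is $\mathcal C^1$, with $F(0,0)=0$ and $\partial_\phi F(0,0)=0$. So $\|F(0,\tilde g)\|\leq C|\tilde g|$, and the Lipschitz constant of $F$ in $\phi$ is as small as we wish on a small neighborhood of $(0,0)$.

To a sequence $(\phi_j)$, associate the solution given by step 1 for $F_j=F(\phi_j,g_{\lambda_j})$. For $\delta$ small, this is a contraction on a small ball of $\mathcal S$. Let $(e_j)$ be its fixed point and put $w_j=w_*+e_j$. Then
\begin{equation}\label{orbit}
w_{j+1}=\cR(w_j,g_{\lambda_j}),\qquad e_0-e\in\cZ,\qquad\|e_j\|\leq C\big(\|e\|+\lambda_0^\gamma\big)2^{-j\gamma}.
\end{equation}

\step3{Gluing the scales.}
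Let $\bu_j$ be the solution given by Lemma \ref{lemflow} for $(w_j,g_{\lambda_j})$, and set
$$\bu(\xi,\eta)=\lambda_j^{-a+i\omega}\,\bu_j(\xi/\lambda_j,\eta/\lambda_j)\qquad\mbox{on }\lambda_j\Delta.$$
Each piece solves \eqref{null} with $G=f+g$. Two consecutive pieces meet along the segment $\{\xi=\lambda_{j+1},\ |\eta|\leq\lambda_{j+1}\}$ and along its mirror image.

On the first segment, their $v$ components agree by \eqref{defR} and \eqref{orbit}. Their $u$ components agree at the corner $\xi=\eta=\lambda_{j+1}$ for the same reason. They also solve the same ODE in $\eta$, so they agree on the whole segment. The second segment is treated symmetrically.

Thus $\bu$ is a continuous solution on $\Pi\cap\{\rho\leq\lambda_0\}$, and \eqref{data} holds with $z=e_0-e$. Finally, Lemma \ref{lemflow} gives $|\bu_j-\bu_*|\leq C(\|e_j\|+|g_{\lambda_j}|)$ on $\Delta$, which implies \eqref{close}.
\end{proof}

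\subsection{Proof of Theorem \ref{thmmain}}

Part (i) was proved in Section \ref{secprofile}.

\step1{A solution near the singular point.}
Apply Proposition \ref{proptrap} with $e=0$ and $\lambda_0$ small. The characteristic data $w_*+z$ are $\mathcal C^r$, so $\bu$ is $\mathcal C^r$ for $t<0$ by (A1) in the Appendix. Through \eqref{reduction}, we obtain a solution $\varphi$ of the equation in \eqref{nld} on
$$\{t\leq0,\ 0<|t|+|x|\leq2\lambda_0\},$$
continuous up to $t=0$, which satisfies
\begin{equation}\label{closephi}
|\varphi-\Psi_n|\leq C(|t|+|x|)^{-a+\gamma},\qquad|\Psi_n|\sim(|t|+|x|)^{-a}.
\end{equation}
The constants do not depend on $\lambda_0$.

\step2{Localization.}
Take $\chi\in\mathcal C_c^\infty((-\frac32\lambda_0,\frac32\lambda_0))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-\lambda_0,\lambda_0]$. Let $\tilde\chi$ be a smooth function equal to $\chi$ for $|x|\geq\frac12\lambda_0$ and to $0$ for $|x|\leq\frac14\lambda_0$.

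For $0<T\leq\frac18\lambda_0$, the function $\tilde\chi\varphi(-T)$ is bounded independently of $T$. Hence, for $T$ small, the solution $\tilde\varphi$ with this datum at time $-T$ exists on $[-T,0]\times\R$. By (A2), $\tilde\varphi=\varphi$ for $\frac58\lambda_0\leq|x|\leq\frac78\lambda_0$. So
$$\psi(t,x)=\begin{cases}\varphi(t-T,x)&\mbox{for }|x|\leq\frac34\lambda_0,\\ \tilde\varphi(t-T,x)&\mbox{for }|x|\geq\frac34\lambda_0\end{cases}$$
is a $\mathcal C^r$ solution on $[0,T)\times\R$ with datum $\psi_0=\chi\varphi(-T)\in\mathcal C^r_c$. It is compactly supported in $x$, and continuous up to $t=T$ away from $x=0$.

The bounds \eqref{closephi} give \eqref{asympt} and \eqref{speed}, so the lifespan is exactly $T$. They also give
$$\int|\psi_0|^2\leq C\int_{|x|\leq2\lambda_0}|x|^{-2a}dx\leq C\lambda_0^{2\sigma_c},$$
which tends to $0$ with $\lambda_0$. This proves (ii).

\step3{The limit at the blow up time.}
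Put $\psi^*(x)=\psi(T,x)$ for $x\neq0$. We have $|\psi(t,x)|\leq C|x|^{-a}$ with a fixed compact support. By dominated convergence, $\psi(t)\to\psi^*$ in $L^q$ for $1\leq q<2k$. By \eqref{closephi} and the symmetry of \eqref{ustar},
$$|x|^a|\psi^*(x)|\to|\Psi_n(0,1)|>0\qquad\mbox{as }x\to0.$$
Since $1-2a=2\sigma_c$ and $H^{\sigma_c}(\R)\subset L^{2k}(\R)$, this implies \eqref{limit}. \qed

\subsection{Proof of Theorem \ref{thmdim} and Corollary \ref{corsmall}}

By \eqref{reduction}, a solution from Theorem \ref{thmmain} defines a plane wave solution $\phi(t,x_1)$ of the equation in dimension $d$. It is bounded on $[0,t_1]\times\R^d$ for each $t_1<T$, and unbounded near $(T,0)$. Let $\psi_0=\chi\phi(0)$, where $\chi\in\mathcal C_c^\infty(\R^d)$ equals $1$ for $|x|\leq2T$. By (A2), a bounded solution on $[0,T)$ with this datum would coincide with $\phi$ for $|x|<2T-t$, which is impossible.

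If $r>d/2$, the standard energy method gives a maximal solution in $H^s$, $s=\lfloor d/2\rfloor+1$, which can be continued as long as it stays in a bounded set of $L^\infty$. Its lifespan is then at most $T$, and it is unbounded. This proves Theorem \ref{thmdim}.

Now let $d=1$. The quantity
$$\mu_n=\int_{|x|\leq|t|}|\Psi_n(t,x)|^{2k}dx$$
does not depend on $t<0$, and $\mu_n\to0$ by \eqref{smallprofile}. Fix $n$ large, and let $\psi$ be given by Theorem \ref{thmmain}. By \eqref{asympt}, as $t\to T$,
$$\int_{|x|\leq T-t}|\psi(t)|^{2k}\to\mu_n,\qquad\int_{|x|\leq T-t}|\psi(t)|^2\to0.$$
Take $t_0$ close to $T$. Multiply $\psi(t_0)$ by a smooth cut off with values in $[0,1]$, equal to $1$ for $|x|\leq T-t_0$ and supported in a slightly larger interval. The resulting datum has norm at most $\delta/2$ in both $L^2$ and $L^{2k}$. By (A2), its lifespan is at most $T-t_0$. This proves Corollary \ref{corsmall}. \qed

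\section*{Appendix}

\noindent{\bf (A1) Regularity for the characteristic problem.} {\it If $G$ and the characteristic data are $\mathcal C^r$, then a continuous solution of \eqref{null} on $\Pi\cap\{\rho\leq\lambda_0\}$ is $\mathcal C^r$ for $\xi+\eta>0$.}

Suppose that $\bu\in\mathcal C^l$ with $0\leq l<r$. The equations give $\partial_\eta u,\partial_\xi v\in\mathcal C^l$. Next, $u(\xi,\cdot)$ solves an ODE in $\eta$ in which the parameter $\xi$ enters only through the datum and through $v$. Both are continuously differentiable in $\xi$. So $\partial_\xi u$ exists and solves the variational equation. The coefficients, the source and the datum of this linear ODE are $\mathcal C^l$, and hence $\partial_\xi u\in\mathcal C^l$. In the same way $\partial_\eta v\in\mathcal C^l$. Thus $\bu\in\mathcal C^{l+1}$.

\medskip
\noindent{\bf (A2) Finite speed of propagation.} {\it Let $G\in\mathcal C^1$. Let $\psi,\psi'$ be two bounded solutions, continuous in time with values in $L^2_{loc}$, in a truncated cone $\{0\leq t\leq t_1,\ |x-x_0|<R-t\}$. If they agree on its base, then they agree in the cone.}

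The difference $w$ solves $\partial_tw+\alpha\cdot\nabla w=F$ with $|F|\leq C|w|$. For a unit vector $\theta$, the matrix $\alpha\cdot\theta$ has norm $1$, so the charge flux through the lateral boundary is outgoing. After mollification in $x$, we get
$$\int_{|x-x_0|<R-t}|w(t)|^2\leq C\int_0^t\int_{|x-x_0|<R-s}|w(s)|^2\,dx\,ds.$$
Gronwall's lemma gives $w=0$.

\medskip
\noindent{\bf (A3) Proof of Theorem \ref{thmglobal}.} In the variables \eqref{reduction},
$$(\partial_t+\partial_x)|u|^2+(\partial_t-\partial_x)|v|^2=0.$$
Integration over the characteristic triangle with apex $(t,x)$ gives
$$\int_0^t|v(s,x-t+s)|^2ds+\int_0^t|u(s,x+t-s)|^2ds\leq\int|\psi_0|^2.$$
Along $s\mapsto(s,x-t+s)$ we have $\frac d{ds}|u|\leq C(|v|+|v|^2|u|)$. By Gronwall's lemma,
$$|u(t,x)|\leq\big(\|u(0)\|_{L^\infty}+C\sqrt t\,\|\psi_0\|_{L^2}\big)\,e^{C\|\psi_0\|^2_{L^2}}.$$
The analogous bound holds for $v$, so the solution is global.

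\end{document}
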